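\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand\labelenumi{(\roman{enumi})}

\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\sing}{\mathfrak{S}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rk}{rk}

\title{The Birch--Goldbach problem over function fields\\ in linearly many variables}
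\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hardy--Littlewood heuristic suggests that a nonsingular system of $R$
equations of degree $d$ has the expected number of solutions in primes once the
number of variables exceeds a constant multiple of $Rd$. The known theorems for
general equations need exponentially many variables. We prove the prediction over
$\F_q[t]$, for every fixed sufficiently large $q$ of characteristic greater than
$d$, with $300Rd$ variables and a power-saving error term. In particular, prime
solutions are Zariski dense whenever the local conditions hold. The proof
degenerates the projective line to a chain of lines in order to bound the number
of frequencies at which an exponential sum over primes can be large.
\end{abstract}

\tableofcontents

\section{Introduction}

The circle method has been used to solve equations in primes since the work of
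Vinogradov and Hua on linear and diagonal equations. For equations without
diagonal structure, the model result is the theorem of Birch \cite{Birch}, which
counts integer solutions when the number of variables is large in terms of the
degree. Bourgain, Gamburd, and Sarnak \cite{BGS} drew attention to the question
of when points with prime coordinates are Zariski dense on an affine variety, and
Cook and Magyar \cite{CM} proved an analogue of Birch's theorem in prime
variables. This circle of questions is known as the Birch--Goldbach problem.

Much of the later work concerns the number $n$ of variables. Yamagishi \cite{Yam}
obtained a bound of the shape $d^{O(1)}4^d$ for one nonsingular form of degree
$d$, and Liu and Zhao \cite{LZ} showed that $n\ge 4^{d+2}d^2R^5$ suffices for a
nonsingular system of $R$ forms. See Diao and Yamagishi \cite{DY} for recent work
on hypersurfaces. On the other hand, the expected main term grows as soon as
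$n>Rd$, and square-root cancellation on the minor arcs would be enough when
$n>2Rd$.

We study the problem over $\F_q[t]$, where a \emph{prime} is a monic irreducible
polynomial. Write $K=\F_q(t)$, $K_\infty=\F_q(\!(1/t)\!)$, and
$O_\infty=\F_q[\![1/t]\!]$. For a prime $\pi$, let $O_\pi$ be the completion of
$\F_q[t]$ at $\pi$.

\begin{defn}
Let $f=(f_1,\ldots,f_R)$ be polynomials of degree $d$ in $x_1,\ldots,x_n$ with
coefficients in $\F_q[t]$, and let $F=(F_1,\ldots,F_R)$ be their homogeneous parts
of degree $d$. The system $f$ is \emph{nonsingular} if the Jacobian matrix of $F$
has rank $R$ at every nonzero solution of $F=0$ in $\overline K^n$. It is
\emph{locally soluble in primes} if
\begin{enumerate}
\item for every prime $\pi$, there is a zero of $f$ in $(O_\pi^\times)^n$ at which
the Jacobian matrix of $f$ has rank $R$ over the fraction field of $O_\pi$, and
\item $F$ has a zero in $(K_\infty^\times)^n$ all of whose coordinates have leading
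coefficient $1$.
\end{enumerate}
\end{defn}

\begin{problem}\label{prob}
Is there an absolute constant $C$ such that the Hardy--Littlewood formula for
prime solutions holds for every nonsingular system with $n\ge CRd$?
\end{problem}

For solutions in arbitrary polynomials, Lee \cite{Lee} carried Birch's theorem
over to $\F_q[t]$, again with exponentially many variables. For large $q$ of
characteristic greater than $d$, Hase-Liu \cite{HLBirch} recently showed that
quadratically many variables suffice for a smooth hypersurface. Linear bounds for
Waring's problem, over large finite fields of large enough characteristic, are due
to Sawin \cite{Sawin} and Hase-Liu \cite{HLWaring}. For prime solutions of general
nonsingular equations, we know of no bound in the literature that is better than
exponential in $d$, over either $\Z$ or $\F_q[t]$.

We answer Problem \ref{prob} affirmatively over every sufficiently large finite
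field of characteristic greater than $d$. To state the formula, fix an integer
$h\ge0$ bounding the degrees in $t$ of the coefficients of $f$, and fix integers
$\kappa_1,\ldots,\kappa_n\ge0$. For an integer $e>\max_i\kappa_i$, put
\[
e_i=e-\kappa_i,\qquad m=de+h.
\]
Let $P_e$ be the space of polynomials of degree at most $e$ and $M_e$ the set of
monic polynomials of degree $e$. Consider the compact ring and the embedding
\[
\OO=O_\infty\times\prod_\pi O_\pi,\qquad
\iota_e\colon P_e\to\OO,\quad x\mapsto\big(t^{-e}x,(x)_\pi\big).
\]
For a place $v$ of $K$, let $\nu_v$ be the additive Haar measure of $O_v^n$
restricted to
\[
\Omega_\infty=\prod_{i=1}^n t^{-\kappa_i}\big(1+t^{-1}O_\infty\big)
\qquad\text{or}\qquad \Omega_\pi=(O_\pi^\times)^n,
\]
and normalized to have mass $1$. Put $\Phi_\infty=t^{-h}F$ and $\Phi_\pi=f$. Taking
products over $v$ gives a probability measure $\nu$ on $\OO^n$ and a map
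$\Phi\colon\OO^n\to\OO^R$. Densities on $\OO^R$ and $O_v^R$ are taken with respect
to the Haar probability measure.

\begin{thm}\label{thm:main}
Let $d\ge2$, $R\ge1$, and
\[
n\ge300Rd.
\]
Suppose that $\F_q$ has characteristic $p>d$ and that $q\ge(3d^2)^{10^6R^2d^2}$. Let
$f$ be a nonsingular system and $w$ a locally constant function on $\OO^n$. Then
the measure $\Phi_*(w\nu)$ has a continuous density $\sing_w$, and there is
$\eta>0$ such that, for all $e$ and all $b\in P_m^R$,
\[
\sum_{\substack{x_i\in M_{e_i}\ \mathrm{prime}\\ f(x)=b}}w(\iota_ex)
=\frac{q^{e_1+\cdots+e_n-R(m+1)}}{e_1\cdots e_n}
\Big(\sing_w(\iota_mb)+O\big(q^{-\eta e}\big)\Big).
\]
Suppose further that $w=\prod_vw_v$, where $w_v$ is the indicator function of a
compact open set meeting $\Omega_v$ and $w_v=1$ for almost all $v$. Then
$(\Phi_v)_*(w_v\nu_v)$ has a continuous density $\sigma_v$ for each $v$, and
\[
\sum_v\sup|\sigma_v-1|<\infty,\qquad \sing_w=\prod_v\sigma_v.
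\]
\end{thm}

Here and below, $q$ is fixed and $e$ grows. The exponent $\eta$ and all implied
constants may depend on $q,n,d,R,h,f,w$ and the $\kappa_i$, but not on $e$ or $b$.
For $w=1$, the factor $\sigma_\infty$ is the singular integral and
$\prod_\pi\sigma_\pi$ is the singular series.

\begin{rem}
The order of magnitude $Rd$ is the right one. For $n\le Rd$ the main term tends
to zero. For $R=1$ the formula can still fail at $n=2d$: the equation
$x_1^d+\cdots+x_d^d=x_{d+1}^d+\cdots+x_{2d}^d$ has $\gg q^{de}/e^d$ diagonal
solutions in primes of degree $e$, whereas the formula would give
$O(q^{de}/e^{2d})$. We have not optimized the constant $300$ or the bound on $q$.
The proof does need $q$ to be large, and it gives no result over $\Z$.
\end{rem}

The theorem yields a local--global principle.

\begin{cor}
Under the hypotheses of Theorem \ref{thm:main}, suppose that $f$ is locally
soluble in primes. Then the solutions in primes are Zariski dense in the variety
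$X=\{f=0\}\subset\A^n_K$.
\end{cor}

\begin{proof}
The homogenizations of the $f_j$ define a subscheme of $\PP^n$ whose section at
infinity is smooth of dimension $n-1-R$. This subscheme is therefore a complete
intersection of dimension $n-R\ge2$ with finitely many singular points. It is
geometrically normal and connected, so $X$ is geometrically irreducible.

Let $Y\subsetneq X$ be closed, and fix a prime $\pi$. By the implicit function
theorem, every $\pi$-adic neighborhood of a smooth point of $X$ is Zariski dense
in $X$. So there is a smooth point of $X$ in $\Omega_\pi$ with a compact open
neighborhood that misses $Y$. Let $w_\pi$ be the indicator function of this
neighborhood, and let $w_v=1$ for $v\ne\pi$. After multiplying by a power of $t$,
the given zero of $F$ lies in $\Omega_\infty$ for suitable $\kappa_i$.

For every $v$, the map $\Phi_v$ is now a submersion at some zero lying in the open
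set $\Omega_v\cap\{w_v=1\}$. Hence $\sigma_v(0)>0$ for every $v$, and so
$\sing_w(0)>0$. Theorem \ref{thm:main} with $b=0$ gives prime solutions outside
$Y$.
\end{proof}

Our treatment of the minor arcs follows Pugin \cite{Pugin} and Sawin \cite{Sawin}
in viewing each exponential sum as a complete sum over the coefficients of the
$x_i$. By work of Deligne and Katz, such a sum is controlled by the following
invariant. Write $k=\overline{\F}_q$ and $V_e=P_e\otimes k$.

\begin{defn}
Let $G$ be a form of degree at least $2$, possibly zero, on a finite-dimensional
$k$-vector space $U$. Let $\Sing G\subset U$ be the cone on which all first
derivatives of $G$ vanish. The \emph{rank} $\rk G$ is the codimension of $\Sing G$
in $U$. For a system $F$ of $R$ forms with coefficients in $k[t]$, put
\[
\BB(F)=\max_{t_0\in k}\ \min_{0\ne\lambda\in k^R}
\rk\big((\lambda_1F_1+\cdots+\lambda_RF_R)|_{t=t_0}\big).
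\]
For $Z\subset\{1,\ldots,n\}$, let $F_Z$ be the system in $n-|Z|$ variables obtained
by setting $x_i=0$ for $i\in Z$.
\end{defn}

Rank is additive for sums of forms in disjoint sets of variables. It is lower
semicontinuous in families, because dimension is upper semicontinuous in a closed
family of cones. Moreover, if $U'\subset U$ is a subspace of codimension $j$, then
\begin{equation}\label{eq:restrict}
\dim\Sing(G|_{U'})\le\dim\Sing G+j,\qquad \rk G-2j\le\rk(G|_{U'})\le\rk G.
\end{equation}
Indeed, $U'\cap\Sing G$ is cut out of the cone $\Sing(G|_{U'})$ by $j$ homogeneous
equations, which gives the first two inequalities. It has codimension at most
$\rk G$ in $U'$, which gives the third. In particular,
$\BB(F_Z)\ge\BB(F)-2|Z|$.

The frequencies in the circle method are the linear functionals $\alpha$ on
$P_m^R$. Each one defines a form $\alpha\circ F\colon x\mapsto\alpha(F(x))$ of degree
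$d$ on $V_e^n$. For an effective divisor $D$ on $\PP^1_{\F_q}$, let $\OO_D$ be the
corresponding quotient of $\OO$, which has $q^{\deg D}$ elements. The \emph{degree}
of a continuous $\F_q$-linear functional $\gamma\colon\OO^R\to\F_q$ is the least
degree of a divisor $D$ such that $\gamma$ factors through $\OO_D^R$. The major arcs
are the sets
\[
\MM(r)=\{\gamma\circ\iota_m\colon\deg\gamma\le r\}\subset(P_m^R)^\vee.
\]

Fix a nontrivial additive character $\psi$ of $\F_q$. Let $\Lambda$ be the von
Mangoldt function, which equals $\deg\pi$ on the positive powers of a prime $\pi$
and is zero elsewhere. Recall that $\sum_{x\in M_e}\Lambda(x)=q^e$. For a polynomial
$\varphi$ on the $\F_q$-vector space $P_e^n$, put
\[
S(\varphi)=q^{-e_1-\cdots-e_n}\sum_{x_i\in M_{e_i}}
\Lambda(x_1)\cdots\Lambda(x_n)\,\psi(\varphi(x)),
\]
so that $|S(\varphi)|\le1$. Let $S_F^*(\alpha)$ be the maximum of $|S(\varphi)|$ over
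all $\varphi$ of degree at most $d$ whose part of degree $d$ is $\alpha\circ F$. Set
\[
\delta=\frac1{8(R+2)}.
\]
We say that $F$ has \emph{negligible minor arcs} if, for every choice of the
$\kappa_i$, there is $\eta>0$ such that
\begin{equation}\label{eq:minor}
\sum_{\alpha\notin\MM(\delta e)}S_F^*(\alpha)\ll q^{-\eta e}.
\end{equation}

The proof has three steps. The first, carried out in Section \ref{sec:reduction},
deals with the major arcs and with prime powers.

\begin{prop}\label{prop:reduction}
Let $d\ge 2$. If $F$ and the systems $F_{\{1\}},\ldots,F_{\{n\}}$ have negligible
minor arcs, then the conclusions of Theorem \ref{thm:main} hold.
\end{prop}

The second step shows that few frequencies have small rank. The idea of counting
frequencies according to the codimension of their singular loci is taken from
Hase-Liu's work \cite{HLWaring} on Waring's problem. To obtain such a count for
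arbitrary forms, we degenerate $\PP^1$ to a chain of $e$ lines and let the
frequency degenerate with it. (Breaking a rational curve into lines is a familiar
way to bound the dimension of a space of curves; see \cite{HRS}.) Each line carries
$Rd$ coordinates of the frequency, and each line on which the frequency is nonzero
contributes at least $\BB(F)/3$ to the rank on average. This ratio is the source of
the linear bound.

\begin{prop}\label{prop:dimension}
Let $p>d\ge2$ and $e\ge1$. Let $F$ be a system of $R$ forms of degree $d$ in $n$
variables with coefficients in $P_h$. Suppose that $\BB(F)\ge3Rd$, and put
$\theta=3Rd/\BB(F)$. For a real number $c\ge0$, let
\[
\mathcal A_c=\big\{\alpha\in(V_m^R)^\vee\colon\rk(\alpha\circ F)\le c\big\},\qquad
\Delta(c)=\theta c+R(h+1).
\]
\begin{enumerate}
\item We have $\dim\mathcal A_c\le\Delta(c)$.
\item We have $\#\mathcal A_c(\F_q)\le d^{n(e+1)}q^{\Delta(c)}$.
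\item If $s$ is an integer with $\Delta(c)\le s<e$, then
$\mathcal A_c(\F_q)\subset\MM(ds)$.
\end{enumerate}
\end{prop}

This is proved in Section \ref{sec:dimension}. The third step converts rank into
cancellation over primes. It is essential that the constant in the exponent does
not depend on $d$.

\begin{prop}\label{prop:primes}
Let $p>d\ge2$, and let $\varphi$ be a polynomial of degree at most $d$ on $P_e^n$
whose part of degree $d$ is $G$. Let $G_Z$ be the restriction of $G$ to the subspace
of $V_e^n$ on which $x_i=0$ for $i\in Z$. Suppose that $\rho\ge0$ satisfies
\[
\rk G_Z\ge\rho\,(n-2|Z|)\qquad\text{whenever }|Z|\le n/4.
\]
Then, uniformly in $\varphi$ and $\rho$,
\[
S(\varphi)\ll(2d+1)^{ne}q^{-n\rho/96}.
\]
\end{prop}

The proof is in Section \ref{sec:primes}. As in work over $\Z$ such as \cite{Yam},
we split each prime variable into two factors and study the singular locus of the
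resulting bihomogeneous form.

Together, the three propositions give the theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that $\BB(F)\ge n-R+1$. The pairs $(t_0,x)\in\A^1\times\PP^{n-1}$ at
which $F$ vanishes and its Jacobian matrix has rank less than $R$ form a closed
set. Its image in $\A^1$ is closed and misses the generic point, so we may choose
$t_0\in k$ outside it. Let $G=\sum_j\lambda_jF_j|_{t=t_0}$ with, say,
$\lambda_1\ne0$. By Euler's identity, $G$ vanishes on $\Sing G$. Hence the $R-1$
forms $F_2|_{t=t_0},\ldots,F_R|_{t=t_0}$ have no common zero on $\Sing G$ except the
origin, and $\dim\Sing G\le R-1$.

It follows that $\BB(F_{\{i\}})\ge(n-1)-R$. By Proposition \ref{prop:reduction}, it
is therefore enough to prove \eqref{eq:minor} for every system $F$ in $n\ge299Rd$
variables with $\BB(F)\ge n-R$. For such a system, define
\[
\rho(\alpha)=\min_{|Z|\le n/4}\frac{\rk(\alpha\circ F_Z)}{n-2|Z|}.
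\]
If $|Z|\le n/4$, then $n-2|Z|\ge n/2\ge299R$, and so
\[
\BB(F_Z)\ge n-2|Z|-R\ge\tfrac{298}{299}(n-2|Z|)\ge3Rd.
\]
We may thus apply Proposition \ref{prop:dimension} to $F_Z$ with $c=\rho(n-2|Z|)$,
for any $\rho\ge0$. In this application,
\[
\theta c\le\tfrac{299}{298}\cdot3Rd\rho\le\min\big(4Rd\rho,\ n\rho/99\big).
\]
Part (ii), summed over $Z$, gives
\[
\#\{\alpha\colon\rho(\alpha)\le\rho\}\ll d^{ne}q^{n\rho/99}.
\]
Put $\rho_0=\delta e/(8Rd^2)$. Part (iii), with $s=\lceil4Rd\rho_0\rceil+R(h+1)$,
shows that for large $e$ every $\alpha$ with $\rho(\alpha)\le\rho_0$ lies in
$\MM(\delta e)$. Sort the remaining $\alpha$ by $j=\lfloor\rho(\alpha)\rfloor$ and
apply Proposition \ref{prop:primes}. Since $d(2d+1)\le3d^2$, we obtain
\[
\sum_{\alpha\notin\MM(\delta e)}S_F^*(\alpha)
\ll(3d^2)^{ne}\sum_{j\ge\lfloor\rho_0\rfloor}q^{n(j+1)/99-nj/96}
\ll(3d^2)^{ne}q^{-n\rho_0/3168}.
\]
Finally,
\[
\frac{\rho_0}{3168}=\frac{e}{202752\,R(R+2)d^2}\ge\frac e{608256\,R^2d^2},
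\]
so the lower bound on $q$ gives \eqref{eq:minor}.
\end{proof}

\section{Reduction from the asymptotic formula to the minor arcs}
\label{sec:reduction}

This section is devoted to Proposition \ref{prop:reduction}. We use the following
form of the prime number theorem, which is a consequence of Weil's Riemann
hypothesis for the characters introduced by Hayes \cite{Hayes}; see \cite{Rhin}.
Let $g$ be monic and $\ell\ge0$. Call two monic polynomials equivalent if they are
congruent modulo $g$ and give the same value of $t^{-\deg x}x$ modulo
$t^{-\ell-1}O_\infty$. The polynomials prime to $g$ form
$H=q^\ell\,\#(\F_q[t]/g)^\times$ classes, and for each such class $\mathcal C$,
\begin{equation}\label{eq:pnt}
\sum_{x\in M_e\cap\,\mathcal C}\Lambda(x)=\frac{q^e}H+O\big((\ell+\deg g+1)q^{e/2}\big),
\end{equation}
with an absolute implied constant.

\begin{proof}[Proof of Proposition \ref{prop:reduction}]
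The value of $\eta>0$ may decrease from line to line. Put
\begin{align*}
S_w(\alpha)&=q^{-e_1-\cdots-e_n}\sum_{x_i\in M_{e_i}}w(\iota_ex)\,
\Lambda(x_1)\cdots\Lambda(x_n)\,\psi\big(\alpha(f(x))\big),\\
I(\gamma)&=\int w(x)\,\psi\big(\gamma(\Phi(x))\big)\,d\nu(x).
\end{align*}
By orthogonality,
\begin{equation}\label{eq:orth}
\sum_{\substack{x_i\in M_{e_i}\\ f(x)=b}}w(\iota_ex)\prod_i\Lambda(x_i)
=q^{e_1+\cdots+e_n-R(m+1)}\sum_\alpha S_w(\alpha)\,\psi(-\alpha(b)).
\end{equation}
The function $w$ factors through $\OO_{D_0}^n$ for some divisor $D_0$. Expanding it
in additive characters adds only linear terms to the phase. As $d\ge2$, this shows
that $S_w(\alpha)\ll S_F^*(\alpha)$.

\emph{The major arcs.} The map $P_m\to\OO_D$ induced by $\iota_m$ is the restriction
to $D$ of sections of $\mathcal O_{\PP^1}(m)$, so it is surjective for
$\deg D\le m+1$. Hence $\gamma\mapsto\gamma\circ\iota_m$ is injective on functionals
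of degree at most $(m+1)/2$. For an integer $r\ge0$ there are at most $2q^r$
effective divisors of degree $r$, and every effective divisor of smaller degree is
contained in one of them. So there are at most $2q^{(R+1)r}$ functionals of degree
at most $r$.

Let $\gamma$ factor through $\OO_D^R$, where $\deg D\le r\le e$. For $x\in P_e^n$ we
have
\[
t^{-m}f(x)\equiv t^{-h}F(t^{-e}x)\pmod{t^{-e}O_\infty},
\]
and therefore $\gamma(\iota_mf(x))=\gamma(\Phi(\iota_ex))$. Thus
$S_w(\gamma\circ\iota_m)$ and $I(\gamma)$ are the integrals of one bounded function
on $\OO_{D+D_0}^n$ against two product probability measures. The $i$-th factor of
the first measure is the image of $q^{-e_i}\Lambda$ on $M_{e_i}$, and the second
measure is the image of $\nu$.

Apply \eqref{eq:pnt} with $g$ defining the finite part of $D+D_0$ and with $\ell$ its
multiplicity at infinity. Summing over the classes shows that corresponding factors
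differ by $O(eq^{r-e/2})$ in total variation. This also accounts for the polynomials
not prime to $g$, since both factors have mass $1$. Total variation is subadditive
over products, so $S_w(\gamma\circ\iota_m)=I(\gamma)+O(eq^{r-e/2})$. As
$2\delta(R+2)=1/4$, it follows that
\begin{equation}\label{eq:major}
\sum_{\deg\gamma\le2\delta e}\big|S_w(\gamma\circ\iota_m)-I(\gamma)\big|\ll eq^{-e/4}.
\end{equation}

\emph{The density.} Given a large integer $r$, take $e=4(R+2)r$, so that
$r=2\delta e$. By the injectivity above, the functionals of degree exactly $r$ give
distinct frequencies outside $\MM(\delta e)$. Now \eqref{eq:minor} and
\eqref{eq:major} give
\begin{equation}\label{eq:tail}
\sum_{\deg\gamma=r}|I(\gamma)|\ll q^{-\eta r}.
\end{equation}
The functions $\psi\circ\gamma$ are the characters of $\OO^R$. So the Fourier
coefficients of $\Phi_*(w\nu)$ are absolutely summable, and this measure has the
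continuous density
\[
\sing_w(\beta)=\sum_\gamma I(\gamma)\,\psi(-\gamma(\beta)).
\]
Returning to general $e$, we combine \eqref{eq:minor}, \eqref{eq:major}, and
\eqref{eq:tail} to get
\begin{equation}\label{eq:total}
\sum_\alpha S_w(\alpha)\,\psi(-\alpha(b))=\sing_w(\iota_mb)+O(q^{-\eta e}),
\end{equation}
uniformly in $b$.

Suppose that $w=\prod_vw_v$ is as in the theorem. Then
$I(\gamma)=\prod_vI_v(\gamma_v)$, where $I_v$ is the Fourier transform of
$(\Phi_v)_*(w_v\nu_v)$. We have $0<I_v(0)\le1$, and $I_v(0)=1$ for almost all $v$.
Restricting \eqref{eq:tail} to functionals supported at one place gives
$\sum_v\sum_{\gamma_v\ne0}|I_v(\gamma_v)|<\infty$. Fourier inversion now yields the
continuous densities $\sigma_v$, the convergence of $\sum_v\sup|\sigma_v-1|$, and
the product formula.

\emph{Prime powers.} Fix $i$ and $x_i\in M_{e_i}$. As a polynomial in the other
coordinates, $\alpha(f(x))$ has degree at most $d$, and its part of degree $d$ is
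$\alpha\circ F_{\{i\}}$. Apply orthogonality in these coordinates, using the trivial
bound on $\MM(\delta e)$ and \eqref{eq:minor} for $F_{\{i\}}$ elsewhere. Since
$\#\MM(\delta e)\le2q^{e/8}$, we find that
\[
\sum_{\substack{x_j\in M_{e_j}\ (j\ne i)\\ f(x)=b}}\ \prod_{j\ne i}\Lambda(x_j)
\ll q^{(n-1)e-Rm+e/8},
\]
uniformly in $x_i$ and $b$. The sum of $\Lambda$ over the elements of $M_{e_i}$ that
are not prime is $O(q^{e/2})$. So the terms on the left of \eqref{eq:orth} in which
some coordinate is not prime contribute $O(q^{ne-Rm-3e/8})$. In all other terms,
$\prod_i\Lambda(x_i)=e_1\cdots e_n$. The asymptotic formula now follows from
\eqref{eq:orth} and \eqref{eq:total}.
\end{proof}

\section{Dimension of the spaces of frequencies of small rank}
\label{sec:dimension}

We treat the three parts of Proposition \ref{prop:dimension} in order.

\begin{proof}[Proof of Proposition \ref{prop:dimension}(i)]
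The statement is geometric, and translation of $t$ by an element of $k$ preserves
every $V_j$. So we may assume that the maximum defining $\BB=\BB(F)$ is attained at
$t_0=0$. Write $F_j=\sum_{s=0}^ht^sF_{j,s}$, where the $F_{j,s}$ are forms over $k$.
For $1\le j\le R$ and $0\le l\le m$, let $\alpha_{j,l}$ be the value of $\alpha$ on
the vector with $t^l$ in position $j$ and zeros elsewhere.

\emph{The degeneration.} Put $\omega(i)=(e-i)^2$ for $0\le i\le e$. For
$0\le l\le de$, let
\[
W(l)=\min\big\{\omega(i_1)+\cdots+\omega(i_d)\colon
0\le i_1,\ldots,i_d\le e,\ i_1+\cdots+i_d=l\big\},
\]
and for $l>de$ let $W(l)=de-l$. Since $\omega$ is strictly decreasing, so is $W$.
Since $\omega$ is strictly convex, the minimum is attained exactly when any two of
$i_1,\ldots,i_d$ differ by at most $1$. Call such tuples \emph{balanced}.

For $\tau\in k^\times$, make the invertible linear substitutions
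\[
x=\sum_{i=0}^e\tau^{\omega(i)}y_it^i\quad(y_i\in k^n),\qquad
\alpha_{j,l}=\tau^{-W(l)}\beta_{j,l},
\]
and write $\alpha(F(x))=G_{\tau,\beta}(y)$. Consider a term of $t^sF_{j,s}(x)$ that is
a product of one coordinate of each of $y_{i_1},\ldots,y_{i_d}$. It is paired with
$\beta_{j,l}$, where $l=s+i_1+\cdots+i_d$, and the exponent of $\tau$ attached to it
is
\[
\omega(i_1)+\cdots+\omega(i_d)-W(l)\ \ge\ W(l-s)-W(l)\ \ge\ 0.
\]
This exponent is zero exactly when $s=0$ and the tuple is balanced. Hence
$G_{\tau,\beta}$ is a polynomial in $\tau$, and $G_{0,\beta}$ is the sum of the terms
with $s=0$ and balanced indices.

The set of pairs $(\tau,\beta)$ with $\tau\in\A^1$ and $\rk G_{\tau,\beta}\le c$ is
closed, and its fibers over $\A^1$ are cones. For $\tau\ne0$ the fiber is isomorphic
to $\mathcal A_c$. By semicontinuity,
\begin{equation}\label{eq:limit}
\dim\mathcal A_c\le\dim\{\beta\colon\rk G_{0,\beta}\le c\}.
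\end{equation}

\emph{The special fiber.} Fix $\beta$. Call $i\in\{0,\ldots,e-1\}$ \emph{active} if
$\beta_{j,l}\ne0$ for some $j$ and some $l$ with $di\le l<d(i+1)$. Suppose there are
$a$ active indices. Choose a set $J$ of at least $a/3$ of them that lie in one
residue class modulo $3$.

Since $p>d$, the binomial coefficients $\binom ds$ are nonzero in $k$. So for each
$i\in J$ we can choose $(u_i,v_i)\in k^2$ such that the numbers
\[
\lambda_{i,j}=\sum_{s=0}^d\binom ds\beta_{j,di+s}\,u_i^{d-s}v_i^s\qquad(1\le j\le R)
\]
are not all zero. Restrict $G_{0,\beta}$ to the subspace given by
\[
y_i=u_iz_i,\qquad y_{i+1}=v_iz_i\qquad(i\in J,\ z_i\in k^n),
\]
with all other $y_i$ equal to zero. The pairs $\{i,i+1\}$ with $i\in J$ are at
distance at least $2$ from one another. Thus every balanced term that survives has
all its indices in a single pair. Conversely, every tuple of indices from one pair
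is balanced. Since
\[
F_{j,0}\big(t^i(u_i+v_it)z_i\big)=t^{di}(u_i+v_it)^dF_{j,0}(z_i),
\]
the restricted form is
\[
\sum_{i\in J}\ \sum_{j=1}^R\lambda_{i,j}F_{j,0}(z_i).
\]
This is a sum of $|J|$ forms in disjoint sets of variables, each of rank at least
$\BB$. By \eqref{eq:restrict}, we conclude that $\rk G_{0,\beta}\ge a\BB/3$.

If $\rk G_{0,\beta}\le c$, there are therefore at most $3c/\BB$ active indices. Each
accounts for $Rd$ coordinates of $\beta$, and there are $R(h+1)$ further coordinates
with $l\ge de$. So the set on the right of \eqref{eq:limit} lies in a finite union of
coordinate subspaces of dimension at most $\Delta(c)$.
\end{proof}

For the point count we need three standard facts. Define the degree of a closed
subset of affine space over $k$ to be the sum of the degrees of its irreducible
components. A set defined by $N$ equations of degree at most $d$ has degree at most
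$d^N$, and passing to the closure of a linear projection does not increase the
degree \cite{Heintz}. A closed set $Y$, whatever its field of definition, contains
at most $(\deg Y)\,q^{\dim Y}$ points with coordinates in $\F_q$ \cite{LR}.

We do not bound the degree of $\mathcal A_c$ itself. Instead we place its rational
points on another variety, of controlled degree, that obeys the same dimension
bound.

\begin{proof}[Proof of Proposition \ref{prop:dimension}(ii)]
Put $N=n(e+1)$. We may assume that $c$ is an integer with $c\le N$. The incidence
variety
\[
\Sigma=\big\{(\alpha,x)\in(V_m^R)^\vee\times V_e^n\colon x\in\Sing(\alpha\circ F)\big\}
\]
is defined by $N$ equations of degree at most $d$. For an integer $c'$, let
$\Sigma_{c'}$ be the locally closed part on which $\rk(\alpha\circ F)=c'$. By part
(i),
\[
\dim\Sigma_{c'}\le\Delta(c')+N-c'.
\]

For each of the finitely many $\alpha\in\mathcal A_c(\F_q)$, the cone
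$\Sing(\alpha\circ F)$ has dimension at least $N-c$. A general linear surjection
$V_e^n\to\A^{N-c}$ over $k$ is dominant on all of these cones. Let $L$ be a general
fiber of such a map, and let $\Sigma_L$ be the part of $\Sigma$ where $x\in L$. Then
$L$ meets all of these cones. Moreover, for every $c'>c$,
\[
\dim(\Sigma_{c'}\cap\Sigma_L)\le\Delta(c')+N-c'-(N-c)
=\Delta(c)-(1-\theta)(c'-c)\le\Delta(c),
\]
because $\theta\le1$.

Let $Y$ be the closure of the projection of $\Sigma_L$ to $(V_m^R)^\vee$. It contains
$\mathcal A_c(\F_q)$ and has degree at most $d^N$. The pieces of $\Sigma_L$ with
$c'>c$ have dimension at most $\Delta(c)$, and the other pieces project into
$\mathcal A_c$. Hence $\dim Y\le\Delta(c)$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dimension}(iii)]
Let $\alpha\in\mathcal A_c(\F_q)$. For $u\in V_s$, define a functional $\alpha_u$ on
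$V_{m-ds}^R$ by $\alpha_u(y)=\alpha(u^dy)$. For $x\in V_{e-s}^n$ we have
$\alpha_u(F(x))=\alpha(F(ux))$, so $\rk(\alpha_u\circ F)\le c$ by
\eqref{eq:restrict}. By part (i), with $e-s$ in place of $e$, the image of the
morphism $u\mapsto\alpha_u$ has dimension at most $\Delta(c)<s+1=\dim V_s$. The fiber
over $0$ is nonempty, so it has positive dimension and contains some $u\ne0$.

Thus the conditions $\alpha(gV_{m-ds}^R)=0$ have a nonzero solution $g=u^d$ in
$V_{ds}$. These conditions are linear in $g$ and defined over $\F_q$, so they also
have a nonzero solution $g\in P_{ds}$. Let $D$ be the divisor of finite zeros of $g$
plus $(ds-\deg g)\cdot\infty$. It has degree $ds$, and the surjection $P_m\to\OO_D$
has kernel $gP_{m-ds}$. So $\alpha$ factors through $\OO_D^R$, and hence
$\alpha\in\MM(ds)$.
\end{proof}

\section{From ranks of forms to exponential sums over primes}
\label{sec:primes}

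It remains to establish Proposition \ref{prop:primes}. We write $\E$ for the average
over a finite set. The input from \'etale cohomology is Katz's estimate for singular
exponential sums \cite{KatzSing}, with the explicit constant used in \cite{Sawin}.
We recall how it follows from Deligne's theorems.

\begin{lem}\label{lem:katz}
Let $H\in\F_q[X_1,\ldots,X_N]$ have degree at most $D$, where $D\ge2$ is prime to
$p$. If its part of degree $D$ has rank $r$, then
\[
\big|\E_{X\in\F_q^N}\,\psi(H(X))\big|\le3(D+1)^Nq^{-r/2}.
\]
\end{lem}

\begin{proof}
We may assume that $r\ge1$. By Bertini's theorem, there is an $r$-dimensional
subspace of $k^N$ on which the part of degree $D$ is a nonsingular form. Let
$\mathcal L$ be the Artin--Schreier sheaf attached to $\psi$ and $H$. On every
translate of this subspace, the compactly supported cohomology of $\mathcal L$ is
concentrated in degree $r$ \cite[Lemme 8.5]{WeilI}. The Leray spectral sequence for
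the projection along the subspace then gives $H_c^i(\A^N_k,\mathcal L)=0$ for
$i>2N-r$. The Frobenius eigenvalues on $H_c^i$ have absolute value at most $q^{i/2}$
\cite[\S3.3]{WeilII}, and the sum of the dimensions of these groups is at most
$3(D+1)^N$ \cite[Theorem 12]{KatzBetti}. The trace formula gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:primes}]
Put $\kappa=1+\max_i\kappa_i$ and $T=\lfloor\rho/3\rfloor-\kappa$. If $T<1$, then
$\rho$ is bounded and the estimate $|S(\varphi)|\le1$ suffices. So assume $T\ge1$.
The hypothesis for $Z=\emptyset$ gives $\rho\le e+1$, and hence
\[
3T\le e_i-2\qquad(1\le i\le n).
\]

\emph{Decomposing $\Lambda$.} Let $\mu$ be the M\"obius function and $*$ Dirichlet
convolution on monic polynomials. Use the subscripts $<$ and $\ge$ for restriction
to degrees less than $T$ and at least $T$. From $\Lambda*1=\deg$ we obtain Vaughan's
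identity (compare \cite[\S13.4]{IK})
\[
\Lambda=\Lambda_{<}+\mu_{<}*\deg-(\mu_{<}*\Lambda_{<})*1+\mu_{\ge}*(\Lambda_{\ge}*1).
\]
The first term vanishes on $M_{e_i}$. The functions $|\mu_<*\Lambda_<|$ and
$\Lambda_\ge*1$ are bounded by $\deg$. Sort the other terms by the degrees of the two
factors. This writes $\Lambda$ on $M_{e_i}$ as a sum of at most $3(e+1)$ functions
$e\cdot(a*b)$, where $a$ is supported on $M_A$, $b$ is supported on $M_B$,
$A+B=e_i$, and $|a|,|b|\le1$. Each of these is of one of two types:
\begin{itemize}
\item[(I)] $A<T$, and $b=1$ on $M_B$;
\item[(II)] $A\ge T$ and $B\ge T$.
\end{itemize}
Indeed, the last term of the identity is of type (II). In the two middle terms $b$
is constant and $A<2T$, so that $B\ge T$; the constant can be absorbed into $a$.

We make the terms of type (I) bilinear by Vinogradov's device of shifting by a
product \cite[\S8.5]{IK}. In such a term $B-1\ge2T$, so we can write $B-1=A'+B'$
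with $A',B'\ge T$. For $y\in M_{A'}$ and $z\in M_{B'}$, the map $v\mapsto v+yz$
permutes $M_B$. Hence, for any function $\chi$,
\[
\E_{u\in M_A,\,v\in M_B}\ a(u)\chi(uv)
=\E_{u\in M_A,\,v\in M_B}\ a(u)\ \E_{y\in M_{A'},\,z\in M_{B'}}\ \chi(uv+uyz).
\]

Apply the decomposition in every coordinate. In the coordinates of type (I), use
the triangle inequality to fix $u$ and $v$. We find that
$|S(\varphi)|\le(3e(e+1))^n\max|\mathcal E|$, where $\mathcal E$ runs over averages of
the form
\[
\mathcal E=\E_{y_i\in M_{A_i},\ z_i\in M_{B_i}}\ a(y)\,b(z)\,
\psi\big(\varphi(x^0+gyz)\big).
\]
Here $|a|,|b|\le1$, the vector $x^0\in P_e^n$ is fixed,
$gyz=(g_iy_iz_i)_{1\le i\le n}$ for fixed monic polynomials $g_i$, and
\begin{equation}\label{eq:shape}
\deg g_i<T,\qquad A_i,B_i\ge T,\qquad e_i-1\le\deg g_i+A_i+B_i\le e_i.
\end{equation}
In a coordinate of type (II) we have $x_i^0=0$ and $g_i=1$.

\emph{Removing the weights.} Put $\xi(y,z)=\varphi(x^0+gyz)$. Two applications of the
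Cauchy--Schwarz inequality give
\[
|\mathcal E|^4\le\E_{y,y',z,z'}\ \psi\big(\xi(y,z)-\xi(y',z)-\xi(y,z')+\xi(y',z')\big).
\]
The phase is a polynomial of degree at most $2d$ in the non-leading coefficients of
$y,y',z,z'$, of which there are at most $2ne$. Its part of degree $2d$ is
\[
\widetilde G(y,z)-\widetilde G(y',z)-\widetilde G(y,z')+\widetilde G(y',z'),
\]
where $\widetilde G(y,z)=G(gyz)$, regarded as a form on
$\prod_i(V_{A_i-1}\times V_{B_i-1})$. Restricting to $y'=z'=0$ leaves
$\widetilde G$. So, by \eqref{eq:restrict} and Lemma \ref{lem:bilinear} below, the
part of degree $2d$ has rank at least $nT/4-n(\kappa+1)$.

Since $p>d\ge2$, the degree $2d$ is prime to $p$. Lemma \ref{lem:katz} now gives
\[
\mathcal E\ll(2d+1)^{ne/2}q^{-nT/32}\ll(2d+1)^{ne/2}q^{-n\rho/96}.
\]
The factor $(3e(e+1))^n$ is $O((2d+1)^{ne/2})$, and the proposition follows.
\end{proof}

\begin{lem}\label{lem:bilinear}
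Let $G$ and $\rho$ be as in Proposition \ref{prop:primes}, and let
$\kappa=1+\max_i\kappa_i$. Let $T$ be an integer with $1\le T\le\rho/3$, and suppose
that the monic polynomials $g_i$ and the integers $A_i,B_i$ satisfy
\eqref{eq:shape}. Then the form $\widetilde G(y,z)=G(gyz)$ on
$\prod_i(V_{A_i-1}\times V_{B_i-1})$ satisfies
\[
\rk\widetilde G\ge\frac{nT}4-n(\kappa+1).
\]
\end{lem}

\begin{proof}
Regard the elements of $V_j$ as binary forms of degree $j$. For
$(y,z)\in\Sing\widetilde G$, let $Z=\{i\colon y_iz_i=0\}$. For $i\notin Z$, let $E_i$ be
the greatest common divisor of the binary forms $y_i$ and $z_i$, and let $j_i$ be its
degree. It suffices to bound the codimension of the part of $\Sing\widetilde G$ on
which $Z$ and the $j_i$ take given values. Put $j=\sum_{i\notin Z}j_i$.

The condition $y_iz_i=0$ has codimension $\min(A_i,B_i)\ge T$ in the $i$-th factor.
So the factors indexed by $Z$ contribute at least $|Z|T$ to the codimension. This is
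enough if $|Z|>n/4$. Assume from now on that $|Z|\le n/4$.

The point $x=gyz$ lies in the space
\[
U=\bigoplus_{i\notin Z}g_iV_{A_i+B_i-2}.
\]
By \eqref{eq:shape}, each summand has codimension at most $T+\kappa+1$ in $V_e$. Let
$c=\rk(G|_U)$. By \eqref{eq:restrict} and the hypothesis on $G_Z$,
\begin{equation}\label{eq:cU}
c\ge3T(n-2|Z|)-2(n-|Z|)(T+\kappa+1)\ge T(n-4|Z|)-2n(\kappa+1).
\end{equation}
We give two lower bounds for the codimension of the set of possible
$(y_i,z_i)_{i\notin Z}$. The ambient space of these coordinates has dimension
$\dim U+n-|Z|$.

First, the pairs $(y_i,z_i)$ with a common factor of degree $j_i$ form a set of
dimension at most $j_i+(A_i-j_i)+(B_i-j_i)$. So the codimension is at least $j$.

For the second bound, consider the differential
$(\dot y,\dot z)\mapsto z_i\dot y+y_i\dot z$ of multiplication at $(y_i,z_i)$. Its
kernel consists of the pairs $(uy_i/E_i,-uz_i/E_i)$ with $u\in V_{j_i}$. Comparing
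dimensions, we see that its image is $E_iV_{A_i+B_i-2-j_i}$. By the chain rule, the
differential of $G$ at $x$ therefore vanishes on
\[
U_E=\bigoplus_{i\notin Z}g_iE_iV_{A_i+B_i-2-j_i}.
\]
This subspace contains $x$ and has codimension $j$ in $U$. Hence
$x\in\Sing(G|_{U_E})$, a set of dimension at most $\dim U-c+j$ by
\eqref{eq:restrict}. Up to scalars, the tuple $(E_i)$ varies in
$\prod_{i\notin Z}\PP^{j_i}$, which has dimension $j$. So the possible $x$ lie in a
set of dimension at most $\dim U-c+2j$. A nonzero binary form has finitely many
factorizations up to scalars, so each such $x$ comes from a family of
$(y_i,z_i)_{i\notin Z}$ of dimension $n-|Z|$. The codimension is thus at least
$c-2j$.

Since $\max(j,c-2j)\ge c/3$, it follows from \eqref{eq:cU} that the total codimension
is at least
\[
|Z|T+\frac c3\ \ge\ \frac{(n-|Z|)T}3-n(\kappa+1)\ \ge\ \frac{nT}4-n(\kappa+1).
\qedhere
\]
\end{proof}

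\end{document}
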